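\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\g{\mathfrak{g}}
\def\h{\mathfrak{h}}
\def\n{\mathfrak{n}}
\def\bo{\mathfrak{b}}
\def\ab{\mathfrak{a}}
\def\Lz{\mathfrak{L}}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\WW{\mathbb{W}}
\def\M{\mathbb{M}}
\def\OO{\mathcal{O}}
\def\X{\mathcal{X}}
\def\U{\mathcal{U}}
\def\F{\mathcal{F}}
\def\T{\mathsf{T}}
\def\bb{\mathsf{b}}
\def\tc{\mathsf{t}}
\def\pd{\partial}
\def\al{\alpha}
\def\lam{\lambda}
\def\ep{\epsilon}
\def\ve{\varepsilon}
\def\vp{\varphi}
\def\Ad{\operatorname{Ad}}
\def\ad{\operatorname{ad}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\Res{\operatorname{Res}}

\title[Gibbs ensembles and Hitchin systems]{Generalized Gibbs ensembles of the Drinfeld--Sokolov hierarchies and quantum Hitchin systems}
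\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every simple Lie algebra, generalized Gibbs ensembles of the Drinfeld--Sokolov hierarchy in real Miura variables, with arbitrarily many Hamiltonians, are constructed on the line. Their transfer operators are shown to be generated by Hamiltonians of quantum Hitchin systems. As an application, the free energy and the derivative of the Floquet exponent are computed exactly from a uniquely determined oper for the Langlands dual Lie algebra. This proves a classical thermodynamic Bethe ansatz for these field theories.
\end{abstract}

\maketitle

\section{Introduction}

The Drinfeld--Sokolov hierarchy \cite{DS} of a simple Lie algebra $\g$ is a commuting family of local Hamiltonians of the principal classical $\mathcal W$-algebra. Feigin and Frenkel \cite{FF95} realized its phase space, in Miura variables, as a homogeneous space of a prounipotent group. Nakatsuka \cite{Na} extended this to a class of non-principal $\mathcal W$-algebras; see \cite{DJKV} for the algebraic theory. Hitchin systems appear in the same geometry \cite{BF}, and the introduction of \cite{Na} ends with the problem of relating them to classical $\mathcal W$-algebras. One relation is old: the critical points of a Hamiltonian form a finite dimensional integrable system with a polynomial Lax matrix \cite{BN,FNR}.

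A basic statistical problem is to solve the \emph{generalized Gibbs ensembles}, the probability measures $e^{-\int H}\prod_x du(x)$ in which $\int H$ is a linear combination of the Hamiltonians. Their thermodynamics is expected to be governed by a classical limit of the thermodynamic Bethe ansatz, cf.\ \cite{DM}. For the Toda lattice this has been established through random matrices \cite{Sp,GM}. Much less is known for fields. The white noise ensemble of the KdV equation is solved by Airy functions \cite{Ha}. Measures attached to higher conservation laws have been constructed on the circle \cite{Zh}, and the Gibbs measure of the defocusing modified KdV equation on the line is studied in \cite{FKV}. We know of no published exact solution for arbitrarily many Hamiltonians and arbitrary $\g$.

The aim of this paper is to give such a solution. We show that the statistical mechanics of the classical hierarchy is a \emph{quantum} Hitchin system, and we determine the oper of its ground state.

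Let $h$ be the Coxeter number and $\Lambda(z)=e+zf_\theta$ the cyclic element. The Lax operator is $\pd_x-u(x)-\Lambda(z)$, where $u$ takes values in the split real Cartan subalgebra $\h_\R$. The Hamiltonians $\int H(a)$ are labelled by the elements $a$ of positive degree in the centralizer of $\Lambda$. We fix a positive multiple $n$ of $h$, put $d=2n+1$, and take
\begin{equation}\label{data}
H=H(a)+(\mu|u),\qquad a=\beta_dz^{2n/h}\Lambda+\dots+\beta_1\Lambda,\quad \beta_d>0,\quad \mu\in\h_\R .
\end{equation}
The terms of $a$ of degree less than $d$ are real and otherwise arbitrary.

Our first result (Theorems \ref{coercive} and \ref{gibbs}) is that $\int H$ is coercive and that its Gibbs ensemble exists on the line. Let $\F$ be its free energy per unit length. Let $\gamma(z)\in\h$ be the Floquet exponent of the random Lax operator, in the sense of \cite{JM}. Its real part gives the Lyapunov exponents, and its imaginary part on the real axis gives the rotation numbers.

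Our second result (Theorems \ref{eigen} and \ref{hitchin}) states that the generator of the transfer operator is a Hamiltonian of a quantum Hitchin system on $\mathbb P^1$, with a simple pole at $0$ and a pole of type $a$ at $\infty$. The ground state is a joint eigenfunction of all the Hamiltonians of this system.

To describe the eigenvalues, choose signs $\ep_i=\pm1$ which are opposite at adjacent nodes of the Dynkin diagram, and put
$$\Gamma_i=\{z\in\R\mid\ep_iz<0\},\qquad D_i=\C\setminus\overline{\Gamma_i}.$$
Identify $\h$ with $\h^*$, the Cartan subalgebra of the Langlands dual Lie algebra ${}^L\g$. Let $p_{-1}\in{}^L\g$ be the sum of the negative Chevalley generators. Let $\lam(z),a^\natural(z)\in\h$ be the diagonal forms of $\Lambda(z),a(z)$ fixed in Section \ref{cyclic}, and let $\mu_-$ be the antidominant Weyl conjugate of $\mu$. Consider the following condition (O) on a holomorphic function $b=\sum_ib_i\al_i:\C\setminus\R\to\h$.
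\begin{enumerate}
\item[(O1)] On both half-planes, $\pd_z+p_{-1}+b(z)$ is gauge equivalent to one and the same algebraic ${}^L\g$-oper on $\C^\times$.
\item[(O2)] Each $b_i$ extends holomorphically to $D_i$ and is real on $-\Gamma_i$.
\item[(O3)] In closed subsectors of $\C\setminus\R$, we have $zb(z)=-a^\natural(z)+O(1)$ as $z\to\infty$, and $zb(z)\to\rho+\mu_-$ as $z\to0$.
\end{enumerate}
Our third result (Theorems \ref{main} and \ref{floquet}) is that \emph{exactly one function $b$ satisfies} (O), \emph{and}
\begin{equation}\label{solution}
\F=\lim_{z\to\infty}\Bigl(\lam(z)\Bigm|zb(z)+a^\natural(z)-\bigl(1-\tfrac dh\bigr)\rho\Bigr),\qquad
\frac{\pd\gamma}{\pd z}=-\frac1h\,\frac{\pd b}{\pd\beta_1}.
\end{equation}
Moreover $b_i=Q_i'/Q_i$, where $Q_i$ has no zeros on $D_i$ and
\begin{equation}\label{TBA}
\im\frac{Q_i'}{Q_i}(y+\mathrm i0)=\prod_j|Q_j(y)|^{-\al_j(\al_i^\vee)},\qquad y\in\Gamma_i .
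\end{equation}
These are the equations of the thermodynamic Bethe ansatz. They have the form of the equilibrium equations of a log-gas, with one species for each simple root and with interaction given by the Cartan matrix. For $\g=\mathfrak{sl}_2$, the function $z^2Q''/Q$ is a polynomial of degree $d$. All but $n$ of its coefficients are explicit in $a$ and $\mu$, and $\F$ is read off from the coefficient of $z^n$. The second formula in \eqref{solution} is the analogue of Spohn's formula \cite{Sp} for the density of states of the Toda lattice.

The proof starts from the left action on the homogeneous space of \cite{FF95,Na}, which preserves $\int H$ up to boundary terms. Integration by parts in the Gibbs ensemble turns it into a Ward identity, whose It\^o correction is exactly the Kac--Moody cocycle at the critical level. It follows that the law of the Weyl solution of the Lax operator is a conformal block with a Wakimoto module inserted at $z$. The use of such blocks to diagonalize Hitchin--Gaudin Hamiltonians is due to Feigin, Frenkel and Reshetikhin \cite{FFR}; see \cite{FFT} for irregular singularities. The link between Wronskian relations and Miura opers is taken from \cite{MV}. The bipartite positivity in Section \ref{spectral} was suggested by the positive part of the zastava spaces \cite{FKRD}.

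We treat only the principal nilpotent element, and we do not study the time evolution of the ensembles.

\section{The Hamiltonians and their symmetries}

\subsection{The cyclic element}\label{cyclic}
Let $\g=\n_-\oplus\h\oplus\n_+$ have rank $r$ and Chevalley generators $e_i,f_i$, which define the real structure. Put $e=\sum e_i$ and $\bo=\h\oplus\n_+$. Let $G$ be the simply connected group, $B$ and $N_\pm$ the corresponding subgroups, and $W$ the Weyl group. The invariant form is normalized by $(\theta|\theta)=2$ for the highest root $\theta$, so that $h^\vee=1+(\rho|\theta)$. Let $V_i$ be the fundamental representation with highest weight $\omega_i$ and highest weight vector $v_i$, and let $v_i^*$ be the coefficient of $v_i$. Values of functions at real $z$ are boundary values from above. A \emph{subsector} is a closed subsector of $\C\setminus\R$ with vertex $0$. We put $\kappa=|z|^{1/h}$.

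Choose $c_i>0$ with $\sum_j\al_i(\al_j^\vee)c_j=(2-2\cos\frac\pi h)c_i$. This is the Perron--Frobenius vector, and the eigenvalue is the smallest one of the Cartan matrix. With principal branches, put
$$\lam(z)=\sum_ic_i(\ep_iz)^{1/h}\al_i^\vee .$$
For $\im z\ge0$ we have $\al_i(\lam)=2\mathrm i\ep_ic_i\sin\frac\pi h\,(-\ep_iz)^{1/h}$. Hence, for $z\ne0$, the real part of $\al_i(\lam)$ vanishes on $\Gamma_i$ and is positive elsewhere. The numbers $\al_i(\lam)$ lie in a cone of angle less than $\pi$. So $\lam$ is regular, and $\omega_i(\lam)$ is a simple eigenvalue of $\lam$ on $V_i$. It has the largest real part, strictly so for $z\in D_i$. On a half-line $\Gamma=\pm\R_{>0}$ we have $\bar\lam=\sigma_\Gamma\lam$, where $\sigma_\Gamma$ is the product of the commuting simple reflections $s_i$ with $\Gamma_i=\Gamma$.

\begin{lemma}\label{free}
For a suitable real lowest root vector $f_\theta$, there is a unique $\eta^0(z)\in N_-$ with $\Lambda(z)=\Ad\eta^0(e+\lam(z))$. It is polynomial in $\lam(z)$, and on a half-line $\Gamma$
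$$\overline{\eta^0}=\eta^0\prod_{\Gamma_i=\Gamma}\exp\bigl(\omega_i(\bar\lam-\lam)f_i\bigr).$$
\end{lemma}
\begin{proof}
Let $I$ be a real basic invariant polynomial. Both $I(\Lambda(z))$ and $I(\lam(z))$ are holomorphic on $\C^\times$ and homogeneous of degree $\deg I/h$. They vanish except for the one invariant of degree $h$, for which both are nonzero real multiples of $z$. We rescale $f_\theta$ to make them equal. By Kostant's theorem \cite{Ko}, $N_-$ acts freely on $e+\h+\n_-$, which is the product of $N_-$ with the spectrum of the invariants. This gives $\eta^0$. The displayed product conjugates $e+\bar\lam$ to $e+\lam$, so the formula follows from uniqueness.
\end{proof}

If $X$ commutes with $\Lambda(z)$, then $\Ad(\eta^0)^{-1}X\in\bo$. We denote its $\h$-component by $X^\natural$.

\subsection{The homogeneous space}
Grade $L\g=\g((w^{-1}))$ by $\deg e_i=1$ and $\deg w=h$. Let $\langle X,Y\rangle$ be the constant term of $(X|Y)$. The centralizer $\ab$ of $\Lambda=\Lambda(w)$ is abelian, and $L\g=\ab\oplus[\Lambda,L\g]$. We have $\ab_{kh}=0$ and $\ab_{kh+1}=\C w^k\Lambda$. On $\mathcal N=\exp L\g_{<0}$ define an $\h$-valued function $u$ and vector fields $\pd$ and $\delta_P$, $(P\in L\g_{<0})$, by
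$$(K\Lambda K^{-1})_{\ge0}=u+\Lambda=:U,\qquad \pd K=UK-K\Lambda,\qquad\delta_PK=PK .$$
They are invariant under the right action of $\mathcal A=\exp\ab_{<0}$.

\begin{theorem}[{\cite{FF95}, \cite[Section 4]{Na}}]\label{coset}
The differential algebra $(\C[\mathcal N/\mathcal A],\pd)$ is the algebra of differential polynomials in $u$.
\end{theorem}

The grading gives $u^{(k)}$ the \emph{weight} $k+1$, and $\delta_P$ changes weights by $\deg P$. From the definitions,
\begin{equation}\label{comm}
\delta_Pu=[P,\Lambda]_0,\qquad[\delta_P,\pd]=\delta_{[U,P]_{<0}},\qquad[\delta_P,\delta_{P'}]=-\delta_{[P,P']}.
\end{equation}
For $a\in\ab_{>0}$ choose a function $\tau_a$ on $\mathcal N$ with $\tau_a(Ke^c)=\tau_a(K)+\langle a,c\rangle$ for $c\in\ab_{<0}$. We take it linear in $a$, real for real $a$, and of weight $j$ for $a\in\ab_j$. Then $H(a)=\pd\tau_a$ and $\delta_P\tau_a$ are differential polynomials. Put $R=KaK^{-1}$. Since $\pd(K^{-1}dK)=K^{-1}du\,K+[\Lambda,K^{-1}dK]$, we have
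\begin{equation}\label{variation}
dH(a)=(du|R_0)+\pd\bigl(d\tau_a-\langle K^{-1}dK,a\rangle\bigr).
\end{equation}
Thus $\int H(a)$ has variational derivative $R_0$. These are the Drinfeld--Sokolov Hamiltonians. We write $H_{kh+1}=H(w^k\Lambda)$. In particular, $\tau_\Lambda=\langle\Lambda,\log K\rangle$ and $H_1=\frac12(u|u)$.

\subsection{Noether charges}
From now on $a$ is as in \eqref{data} and $\tau=\tau_a$. Put
$$q=(u,u',\dots,u^{(n-1)})\in\X=\h_\R^n .$$
A monomial of weight at most $2n+2$ can be reduced to order at most $n$ by integration by parts. So we may choose $\tau$ such that
\begin{equation}\label{reduced}
H=\tfrac12\mathsf B(u^{(n)},u^{(n)})+(\mathsf A(q)|u^{(n)})+\mathsf V(q),
\end{equation}
with polynomials $\mathsf A,\mathsf V$ and a constant symmetric form $\mathsf B$. This form is nondegenerate. Indeed, $\pm\mathsf Bu^{(2n)}$ is the linear part of weight $d$ of $R_0$, which is the isomorphism $L\g_{-d}/\ab_{-d}\to\h$, $X\mapsto\beta_dw^{2n/h}[X,\Lambda]$.

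\begin{lemma}\label{noether}
The formula $\pi_\infty(P)=-\delta_P+\delta_P\tau$ defines a representation of $L\g_{<0}$ by polynomial differential operators on $\X$. Let $p_k$ be the Ostrogradsky momentum of $H$ conjugate to $u^{(k)}$. Then
\begin{equation}\label{symbols}
\delta_P\tau-\sum_{k<n}(p_k|\delta_Pu^{(k)})=\langle P,R\rangle,\qquad H(a)-\sum_{k<n}(p_k|u^{(k+1)})=\langle U,R\rangle .
\end{equation}
\end{lemma}
\begin{proof}
As $\delta_P$ lowers weights, $\delta_Pu^{(k)}$ is a polynomial in $q$ for $k\le n$. By \eqref{comm},
\begin{equation}\label{noetherid}
\delta_PH(a)=\pd(\delta_P\tau)+\delta_{[U,P]_{<0}}\tau .
\end{equation}
The left side has order at most $n$. Taking $P$ for which $\delta_P\tau$ has the largest order, we see that this order is less than $n$. We have $\pi_\infty(P)=-e^\tau\delta_Pe^{-\tau}$, which is a representation. The $1$-form in the parentheses of \eqref{variation} is $\sum(p_k|du^{(k)})$, by the definition of the momenta. Evaluating it on $\delta_P$ and on $\pd$ gives \eqref{symbols}.
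\end{proof}

Since $\mathsf B$ is nondegenerate, $(q,p)$ are coordinates on the jets of order $2n-1$.

\section{Spectral theory and coercivity}\label{spectral}

\subsection{Weyl functions}
Let $u\in C_c^\infty(\R,\h_\R)$. Let $g(x;z)\in G$ be the solution of $g'=(u+\Lambda(z))g$ which equals $e^{x\Lambda}\eta^0$ for $x\ll0$. Put
$$\psi_i=gv_i,\qquad A_i=v_i^*(\psi_i),\qquad m_i=v_i^*(e_i\psi_i)/A_i=A_i'/A_i-\omega_i(u).$$
By Lemma \ref{free}, $\psi_i$ is holomorphic on $D_i$ and real on $-\Gamma_i$. We often use the symmetry $(x,u,z)\mapsto(x/c,cu,c^hz)$, combined with conjugation by $c^{-\rho^\vee}$, and call it \emph{rescaling}.

By Theorem \ref{coset}, the jet of $u$ lifts to an integral curve $K(x)$ of $\pd$ with $K=1$ for $x\ll0$. For $x\gg0$ we have $K=e^{\mathsf c}$, where $\mathsf c\in\ab_{<0}$ and $\langle w^k\Lambda,\mathsf c\rangle=\int H_{kh+1}$. After rescaling to $|z|=1$, the operators $e^{x(\Lambda-\omega_i(\lam))}$, $x\geq0$, are uniformly bounded on $V_i$. Inserting truncations of $K$ into Duhamel's formula, we obtain the asymptotic expansion
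\begin{equation}\label{WKB}
e^{-x\omega_i(\lam)}\psi_i\sim K(x)\eta^0v_i\qquad(z\to\infty,\ \im z\ge0),
\end{equation}
locally uniformly in $x$. In particular $e^{-x\omega_i(\lam)}A_i\to1$ and $m_i=O(\kappa)$.

The vector $v_i\wedge f_iv_i$ is a highest weight vector of weight $2\omega_i-\al_i$. Hence Lemma \ref{free} gives
\begin{equation}\label{wronskian}
\im(\bar A_iA_i')=\im\omega_i(\lam)\prod_{j\ne i}A_j^{-\al_i(\al_j^\vee)},\qquad z\in\Gamma_i .
\end{equation}

\begin{proposition}\label{herglotz}
The function $A_i$ has no zeros for $\im z\ge0$. We have $m_i\ge0$ on $-\Gamma_i$. For $z\in D_i$, the number $m_i$ lies in the convex cone generated by $1$ and $\ep_iz$.
\end{proposition}
\begin{proof}
Suppose that no $A_j(x;\cdot)$ vanishes on the closed half-plane. At $z=0$ we have $g\in B$, $A_j>0$ and $m_j=0$. Hence $A_j>0$ on $-\Gamma_j$, and \eqref{wronskian} gives $\ep_i\im m_i\ge0$ on $\R$. By the Phragm\'en--Lindel\"of principle, $z\mapsto m_i(\ep_iz)$ is a Herglotz function. It is real and nondecreasing on $\R_{>0}$, hence nonnegative there. Such a function has argument between $0$ and $\arg z$. So all the assertions hold at $x$.

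If some $A_j$ has a zero, then by \eqref{WKB} there is a first $x=x_*$ at which this happens. On $-\Gamma_j\cup\{0\}$ we have $A_j'/A_j\ge\omega_j(u)$ for $x<x_*$, so $A_j(x_*)>0$ there. By \eqref{wronskian}, $A_j(x_*)$ has no zero on $\Gamma_j$ either. By Hurwitz's theorem it has no nonreal zero. This is a contradiction.
\end{proof}

Thus $g=\eta\,\bb$ with $\eta\in N_-$ and $\bb\in B$, and
\begin{equation}\label{riccati}
\eta'=U\eta-\eta(e+\chi),\qquad\bb'=(e+\chi)\bb,\qquad\chi=u+\sum m_i\al_i^\vee .
\end{equation}
We call $\eta$ the \emph{Weyl flag}. The vector $\eta v_i=\psi_i/A_i$ is holomorphic on $D_i$. For $v\in V_i$ put $\|v\|=\max_{k\ge1}|v_{(k)}|^{1/k}$, where $v_{(k)}$ is the component of principal depth $k$.

\begin{lemma}\label{apriori}
Let $\delta>0$ and $|\arg\ep_iz|\le\pi-\delta$.
\begin{enumerate}
\item For all $\ell>0$ we have $\|\eta(x)v_i\|\le C_\delta(\kappa+\ell^{-1}+\sup_{[x-\ell,x]}|u|)$.
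\item For every $\ve>0$ there is $\ell$ such that $|\eta(x)v_i-\eta^0v_i|\le\ve$ whenever $|z|=1$ and $|u|\le1/\ell$ on $[x-\ell,x]$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We may change $u$ to the right of $x$, so we may take the supremum over $[x-\ell,x+\ell]$. Suppose that there is a sequence of counterexamples. In each, choose $y$ maximizing $(\ell-|y-x|)\|\eta(y)v_i\|$. Translate and rescale so that $y=0$ and $\|\eta(0)v_i\|=1$. Then $z\to0$. On intervals exhausting $\R$, we have $u\to0$ and $\|\eta v_i\|\le2$. A subsequence converges to $e^{xe}v/A(x)$, where $v\in N_-v_i$, $v\ne v_i$ and $A(x)=v_i^*(e^{xe}v)$. By Proposition \ref{herglotz}, the values of $A'/A$ on $\R$ lie in a cone of angle less than $\pi$. Letting $x\to\pm\infty$, we see that the polynomial $A$ is constant.

By the Bruhat decomposition, the deepest component of $v$ is an extremal vector $v'$ of positive depth. Since $A$ is constant, $v_i^*(e^{xe}v')=0$ for all $x$. Thus a trajectory of $e$ stays in the union of the non-open orbits of the opposite Borel subgroup in $G[v_i]\subset\mathbb P(V_i)$. But $e$ is nowhere tangent to such an orbit, since tangency would force all $e_j$ to annihilate its extremal vector. This is a contradiction.

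(2) Suppose not. By (1) and Montel's theorem, we obtain a limit $\eta(x;z)$, $x\le0$, different from $\eta^0$. It is a bounded solution of \eqref{riccati} with $u=0$, and the conclusions of Proposition \ref{herglotz} hold for it. For $\im z>0$, the element $\re\lam$ is regular dominant. So, as $x\to-\infty$, the flag converges to a fixed point of $e^{x\Lambda}$, and $\chi\to\sigma\lam$ with $\sigma\in W$. By Vitali's theorem $\sigma$ does not depend on $z$, and
$$\sigma\lam=\sum c_j'(\ep_jz)^{1/h}\al_j^\vee,\qquad c_j'\ge0 .$$
Put $\xi_\pm=\sum_{\ep_j=\pm1}c_j\al_j^\vee$, and define $\xi'_\pm$ in the same way from $c'$. Then $\sigma\xi_\pm=\xi_\pm'$. The quotient $|\xi_++\xi_-|^2/(|\xi_+|^2+|\xi_-|^2)$ is half the Rayleigh quotient of the Cartan matrix, so it is minimal exactly on the Perron--Frobenius line. Hence $c'=c$ and $\sigma=1$. The limit point is therefore the attracting point $\eta^0$, and the trajectory is constant. This is a contradiction.
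\end{proof}

By approximation, Lemma \ref{apriori} holds for all locally bounded measurable $u$ vanishing for $x\ll0$. Put $M(x)=1+\sup_{[x-1,x]}|u|$. Using (2) when $M(x)/\kappa$ is small and (1) otherwise, we obtain, in any subsector and for every $\ve>0$,
\begin{equation}\label{chi}
|\chi(x;z)-\lam(z)|\le\ve\kappa+C_\ve M(x).
\end{equation}

\subsection{Trace formula}
The following is an analogue of the trace formulas of \cite{ZF}.

\begin{proposition}\label{trace}
For $u\in C_c^\infty(\R,\h_\R)$ there is a positive measure $\nu$ on $\R$ with $\int H_{kh+1}=\int y^kd\nu(y)$ for all $k\ge0$. In particular $\int H_d\ge0$. If $u$ is supported in an interval of length $L$ and $L\|u\|_2^2\ge1$, then
\begin{equation}\label{mean}
\|u\|_2^{2n+2}\le CL^n\textstyle\int H_d .
\end{equation}
\end{proposition}
\begin{proof}
For $x\gg0$ expand $\psi_i$ in eigenvectors of $\Lambda$. Let $\tc_i(z)$ be the coefficient of $e^{x\omega_i(\lam)}\eta^0v_i$. On $D_i$ it is the locally uniform limit of $e^{-x\omega_i(\lam)}A_i$ as $x\to\infty$. So it has no zeros on $D_i$ and is positive on $-\Gamma_i$. On $\Gamma_i$, only the weights $\omega_i$ and $\omega_i-\al_i$ contribute to the leading behaviour of $A_i$. Calling the second coefficient $\mathsf r_i$, we obtain from \eqref{wronskian}
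$$|\tc_i|^2-|\mathsf r_i|^2=\prod_{j\ne i}\tc_j^{-\al_i(\al_j^\vee)} .$$
Hence $\mathsf l=\sum_j\log\tc_j\,\al_j^\vee$ satisfies $\re\al_i(\mathsf l)\ge0$ on $\Gamma_i$.

Put $\Xi=(\mathsf l|\lam)$. By \eqref{WKB}, $\Xi\sim(\mathsf c(z)|\Lambda(z))=\sum_kz^{-k}\int H_{kh+1}$. Since $\tc_i$ is meromorphic in $z^{1/h}$, we have $\Xi=O(\kappa|\log\kappa|)$ at $0$. On a half-line $\Gamma$, the elements $\im\mathsf l$ and $\re\lam$ are orthogonal, so
$$\im\Xi=\sum_{\Gamma_i=\Gamma}\im\omega_i(\lam)\,(\al_i^\vee|\re\mathsf l).$$
Therefore $d\nu=-\im\Xi(y)\,dy/(\pi y)$ is positive. Cauchy's formula gives $\Xi(z)/z=\int d\nu(y)/(z-y)$, and the first assertion follows.

Let $u$ be supported in $[0,L]$, and first let $|z|=1$. Gronwall's inequality gives $\log|\tc_i|\le C(1+\|u\|_1)$. On $-\Gamma_j$ we have $A_j(x)\ge e^{-C\|u\|_1}$ for $x\ge0$, because $m_j\ge0$. Lemma \ref{apriori} (2), applied at $x=L+\ell$, then gives $\log\tc_j\ge-C(1+L+\|u\|_1)$. After rescaling, we obtain $\re\al_i(\mathsf l)\le C(1+\kappa L+\|u\|_1)$ on $\Gamma_i$. Splitting $\nu$ at $|y|=\kappa^h$ gives
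$$\tfrac12\|u\|_2^2=\nu(\R)\le C\kappa(1+\kappa L+L^{1/2}\|u\|_2)+\kappa^{-2n}\textstyle\int H_d$$
for every $\kappa>0$. Take $\kappa=\ve L^{-1/2}\|u\|_2$ with $\ve$ small.
\end{proof}

\subsection{Coercivity}
Proposition \ref{trace} implies that $\mathsf B$ is positive definite. Put $\|q\|=\max_{k<n}|u^{(k)}|^{1/(k+1)}$. In this subsection a \emph{path} is a function which is locally of Sobolev class $H^n$.

\begin{theorem}\label{coercive}
There is $c>0$ such that $\int H_d\ge c\int(|u^{(n)}|^2+\|q\|^{d+1})$ for all compactly supported paths.
\end{theorem}
\begin{proof}
A jet with $\|q\|\le\ve$ can be joined to zero, in either direction, over a length $1/\ve$ with $|\int H_d|\le C\ve^d$. We call this \emph{closing up}. Closing up the two tails of a compactly supported path and using $\int H_d\ge0$, we get
\begin{equation}\label{segment}
\int_x^yH_d\le\int_\R H_d+C(\|q(x)\|^d+\|q(y)\|^d).
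\end{equation}

\emph{Step 1: $\int H_d\ge c\sup\|q\|^d$.} Otherwise there are paths $u_k$ with $\int H_d\to0$ and $\sup\|q\|=\|q(0)\|=1$. By \eqref{reduced} and \eqref{segment}, a subsequence converges weakly in $H^n_{\rm loc}$ to a path $u\ne0$. It satisfies \eqref{segment} without the first term on the right. A compactly supported perturbation of $u_k$ lowers $\int H_d$ by at most $o(1)$, and the change is affine in $u_k^{(n)}$. So $u$ minimizes under compactly supported perturbations. It therefore solves the Euler--Lagrange equation, which expresses $u^{(2n)}$ as a weighted homogeneous polynomial in the lower derivatives.

Put $\mathsf N=\max_{k<2n}|u^{(k)}|^{1/(k+1)}>0$. By rescaling and compactness of the set of initial data with $\mathsf N=1$, the integral of $|u|^2$ over $[x,x+c/\mathsf N(x)]$ is at least $c'\mathsf N(x)$. Suppose that $\mathsf N\ge\ve$ on an interval of length $L$ containing $[-1,1]$. It follows that the integral of $|u|^2$ over it is at least $c(1+\ve^2L)$, with $c$ independent of $\ve$ and $L$. After closing up, \eqref{mean} shows that $L$ is bounded for fixed $\ve$. So, for small $\ve$, there is such an interval with $\mathsf N=\ve$ at both ends. Closing it up and using \eqref{mean} again, we obtain
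$$(1+\ve^2L)^{n+1}\le C(L+2/\ve)^n\ve^{2n+1}=C\ve(\ve^2L+2\ve)^n .$$
This is false for small $\ve$.

\emph{Step 2.} Let $S_-(q)$ and $S_+(q)$ be the infima of $\int H_d$ over the paths from $0$ to $q$ and from $q$ to $0$. Both are $O(\|q\|^d)$, and $D=S_-+S_+\ge c\|q\|^d$ by Step 1. The additive quantity
$$\mathcal E(x,y)=\int_x^yH_d-\tfrac12\bigl[(S_--S_+)(q)\bigr]_x^y$$
satisfies $\mathcal E(x,y)\ge\frac12|D(q(y))-D(q(x))|$. Hence there are $C_0,c_0>0$ such that $\mathcal E(x,y)\ge c_0$ if $\|q(x)\|=1$ and $\|q(y)\|=C_0^{\pm1}$.

Suppose instead that $C_0^{-1}\le\|q\|\le C_0$ on $[x,x+L]$ and $\mathcal E(x,x+L)\le c_0$. On this interval $\int|u^{(n)}|^2=O(L)$. By \eqref{mean}, $\int|u|^2=o(L)$ as $L\to\infty$. Interpolation gives $\int|q|^2=o(L)$, which is impossible for $L$ large.

After rescaling, we conclude that every $x$ with $q(x)\ne0$ is the left end of an interval $[x,y]$ with $\int_x^y\|q\|^{d+1}\le C\mathcal E(x,y)$. For a given path and $\delta>0$, the lengths of these intervals are bounded below on $\{\|q\|\ge\delta\}$. So finitely many of them, with disjoint interiors, cover this set. Summing, we get $\int\|q\|^{d+1}\le C\int H_d$. The theorem now follows from \eqref{reduced}.
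\end{proof}

\section{Generalized Gibbs ensembles}

\subsection{The transfer operator}
Let $\WW_q$ be the law of the path with initial jet $q$ for which $u^{(n-1)}$ is a Brownian motion with covariance $\mathsf B^{-1}$. Put $\WW=\int\WW_q\,dq$. With a Stratonovich integral, define
$$\U_{[x,y]}=\int_x^y(\mathsf A(q)|\circ du^{(n-1)})+\int_x^y\mathsf V(q),\qquad\T_sf(q)=\WW_q\bigl[e^{-\U_{[0,s]}}f(q(s))\bigr].$$
The measure $e^{-\U}d\WW$ is the meaning of $e^{-\int H}\prod du(x)$, and $\T_s$ is the transfer operator, cf.\ \cite{SSF}. Writing $\nabla_k$ for the gradient in $u^{(k)}$, its generator is
$$\widehat H=\tfrac12\mathsf B^{-1}(\nabla_{n-1}-\mathsf A,\nabla_{n-1}-\mathsf A)+\sum_{k<n-1}(u^{(k+1)}|\nabla_k)-\mathsf V .$$

Put $E(u)=\int(|u^{(n)}|^2+\|q\|^{d+1})$. Let $S(q)$ be the infimum of $\beta_d\int H_d-2cE$ over the paths from $0$ to $q$, where $c>0$ is small. By Theorem \ref{coercive}, $S=O(\|q\|^d)$. It is upper semicontinuous. By Young's inequality, every $H^n$ path on $[0,s]$ satisfies
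\begin{equation}\label{subsolution}
\int_0^sH+S(q(0))-S(q(s))\ge cE(u)-Cs .
\end{equation}

\begin{lemma}\label{expmoment}
There is $p>1$ such that, for every $C_1$,
$$\sup_q\WW_q\Bigl[\exp\Bigl(-p\bigl(\U_{[0,s]}+S(q)-S(q(s))\bigr)+C_1\sup_{[0,s]}|q|\Bigr)\Bigr]<\infty .$$
The bound is locally uniform in $s>0$ and in $\beta_1$.
\end{lemma}
\begin{proof}
We use the variational method of \cite{Fo,BD}. Let $-\Phi$ be the exponent, and $\Phi_k=\max(\Phi,-k)$. Let $\mathbb Q$ be the probability measure proportional to $e^{-\Phi_k}\WW_q$. Its density is bounded. By Girsanov's theorem, $u^{(n-1)}$ is under $\mathbb Q$ a Brownian motion plus the integral of an adapted drift $\vartheta$, and
$$-\log\WW_q[e^{-\Phi_k}]\ge\mathbb Q\Bigl[\Phi+\tfrac12\int\mathsf B(\vartheta,\vartheta)\Bigr].$$
Let $Y$ be the $(n-1)$-fold integral of that Brownian motion, corrected by a polynomial so that its jet vanishes at both ends. Then $\tilde u=u-Y$ is an $H^n$ path with the same end jets as $u$. The difference $\tilde u^{(n)}-\vartheta$ is a polynomial with Gaussian coefficients. The martingale part of $\U$ has mean zero. The rest of $\U+\frac12\int\mathsf B(\vartheta,\vartheta)$ is $\int H(\tilde u)$ plus terms of weight at most $d$ in $\tilde u$. Their coefficients are polynomials in Gaussian processes whose law does not depend on $q$. By Young's inequality, these terms and $C_1\sup|q|$ have mean at most $\ve\mathbb Q[E(\tilde u)]+C_\ve$ in absolute value. By \eqref{subsolution}, the right side above is at least
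$$\bigl(c-2p\ve-C(p-1)\bigr)\mathbb Q[E(\tilde u)]-C'_\ve .$$
Take $\ve$ and $p-1$ small, and let $k\to\infty$.
\end{proof}

\begin{theorem}\label{gibbs}
There are $\F\in\R$ and positive functions $\vp_\pm$, with $e^S\vp_-$ integrable and $e^{-S}\vp_+$ bounded, such that
$$e^{s\F}\T_s\longrightarrow\Bigl(f\mapsto\vp_+\int\vp_-f\Bigr)\qquad(s\to\infty)$$
exponentially fast, as operators for the norm $\sup e^{-S}|f|$. For any nonzero $f\ge0$ in $C_c(\X)$, the measure $f(q(-L))f(q(L))e^{-\U_{[-L,L]}}d\WW$ has mass $e^{-2L\F+O(1)}$. After normalization, it converges as $L\to\infty$ to a stationary mixing measure $\PP$ which does not depend on $f$.
\end{theorem}
\begin{proof}
Under $\WW_q$ the jet $q(1)$ has a bounded positive Gaussian density. So $e^{-S}\T_1e^S$ has a strictly positive kernel $k(q,q')$. By Lemma \ref{expmoment} and Jensen's inequality, the functions $k(q,\cdot)$ are bounded in $L^p$ and in $L^1(e^{|q'|}dq')$. Hence the transposed operator on $L^1(\X)$ is weakly compact, and its square is compact by the Dunford--Pettis theorem. We apply Jentzsch's theorem \cite[Ch.~V, \S6]{Sc}: a strictly positive kernel operator with a compact power has a simple positive eigenvalue, with positive left and right eigenfunctions, and the rest of its spectrum lies in a smaller disc. The operators $\T_s$ commute with $\T_1$, so $\T_s\vp_+=e^{-s\F}\vp_+$ and $\vp_-\T_s=e^{-s\F}\vp_-$. All assertions follow, with
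$$d\PP|_{[x,y]}=e^{(y-x)\F}\vp_-(q(x))\,e^{-\U_{[x,y]}}\vp_+(q(y))\,d\WW.\qedhere$$
\end{proof}

We call $\PP$ the \emph{generalized Gibbs ensemble} and denote its expectation by $\E$. For $f\in C_c^\infty(\X)$, apply It\^o's formula up to the exit time from a large ball and use dominated convergence. This gives $\T_2f-\T_1f=\int_1^2\T_s\widehat Hf\,ds$, and hence
\begin{equation}\label{ground}
\int\vp_-\widehat Hf=-\F\int\vp_-f .
\end{equation}

Let $\PP_-$ be the measure on paths on $(-\infty,0]$ obtained from $\PP$ by omitting the factor $\vp_+(q(0))$. For a functional $\Phi$ of such paths, write
$$\langle\Phi f\rangle=\int\Phi\,f(q(0))\,d\PP_- .$$
From now on $L^p$ refers to the finite measure $e^{S(q(0))}\PP_-$. Lemma \ref{expmoment}, the Markov property and Theorem \ref{gibbs} give, for every $C_1$,
\begin{equation}\label{Mbound}
\Bigl\|\exp C_1\int_x^yM\Bigr\|_{L^1}\le Ce^{C(y-x)}\qquad(x\le y\le0).
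\end{equation}
They also show that the translate $\Phi_{(-s)}$ of a functional by $-s$ has $L^p$ norm at most $C\|\Phi\|_{L^p}$ for $s\geq1$. Approximating by bounded local functionals, we get
\begin{equation}\label{mixing}
\langle\Phi'_{(-s)}\Phi f\rangle\to\E[\Phi']\,\langle\Phi f\rangle\qquad(s\to\infty;\ \Phi,\Phi'\in L^2).
\end{equation}

\subsection{The random Weyl flag}
Let $\bb(y,x)$ be the propagator of the equation $\bb'=(e+\chi)\bb$ from $x$ to $y\ge x$. Its action on $\g/\bo$ is the linearization of the equation for $\eta$. By \eqref{chi}, $\re\al(\chi)\ge2c\kappa-CM$ in a subsector, for all positive roots $\al$. Conjugation by $(\ve\kappa)^{\rho^\vee}$ replaces $e$ by $\ve\kappa e$. So Gronwall's inequality gives
\begin{equation}\label{contraction}
\|\Ad\bb(y,x)\|_{\g/\bo}+\|\Ad\bb(y,x)^{-1}\|_{\n_+}\le C_z\exp\int_x^y(CM-c\kappa),
\end{equation}
where $c,C$ depend only on the subsector.

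For a random path $u$, consider the Weyl flags of the truncations $u1_{[-s,\infty)}$. Interpolate linearly between the truncations at $s$ and $s+1$. The derivative of the flag solves the linearized equation, with a source on $[-s-1,-s]$ bounded by a polynomial in $M$. By \eqref{Mbound} and \eqref{contraction}, the flags converge exponentially fast, almost surely and in any given $L^p$, if $\kappa$ is large. By Lemma \ref{apriori} and Vitali's theorem they converge almost surely for all nonreal $z$. We denote the limit by $\eta(x;z)$. It is stationary under $\PP$, and $\eta v_i$ is holomorphic on $D_i$. It satisfies \eqref{riccati}, Lemma \ref{apriori}, \eqref{chi} and \eqref{contraction}. In particular, all its $z$-derivatives have all moments. The \emph{Floquet exponent} is
$$\gamma(z)=\E\,\chi(0;z).$$
By the ergodic theorem, $\omega_i(\gamma)=\lim_{x\to\infty}x^{-1}\log(A_i(x)/A_i(0))$ almost surely.

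\section{The ground state as a Hitchin eigenfunction}

\subsection{Quantum Hitchin Hamiltonians}
Fix $z\ne0$ and put $t=w-z$. Let $\widehat\g$ be the central extension of $\g((t))$ by the critical cocycle $-h^\vee\Res(\pd_tX|Y)dt$. The central element acts by $1$ in all modules. Put
$$\Lz_z=\{P\in\g[(w-z)^{-1}]\mid P(0)\in\bo,\ P(\infty)\in\n_-\}.$$
This is a Lie subalgebra of $\widehat\g$, and $\g((t))=\Lz_z\oplus\g[[t]]$. For $X\in\g$ with $\n_-$-component $X_-$, the element of $\Lz_z$ with polar part $Xt^{-1}$ is
$$P_X=X/(w-z)+X_-/z .$$
Expansion at $\infty$ embeds $\Lz_z$ into $L\g_{<0}$. So $\Lz_z$ acts on $C_c^\infty(\X)$ by
$$\pi(P)=\pi_\infty(P)+(\mu-\rho|P(0)).$$
The vacuum module $V^{-h^\vee}(\g)$ is free of rank one over $U(\Lz_z)$. Hence each of its elements $Z$ defines a differential operator $Z(z)$ on $\X$, by the relation $Z\otimes f=1\otimes Z(z)f$ in the $\Lz_z$-coinvariants. The operators $Z(z)$ with $Z$ central are the \emph{quantum Hitchin Hamiltonians}. They belong to the Gaudin model \cite{FFR,FFT} with the Verma module of highest weight $\mu-\rho$ at $0$ and the module induced from $\pi_\infty$ at $\infty$.

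\subsection{Wakimoto modules}
Let $\OO=\C[N_-[[t]]]$ be the ring of functions on jets of the big cell of $G/B$. It is a $\g[[t]]$-module, and $G[[t]]$ acts on its field of fractions by $(gF)(\eta)=F(g^{-1}\eta)$. Let $\mathcal H$ be the algebra of differential polynomials in an $\h$-valued variable $b$. For $X\in\h$, we identify $Xt^{-k-1}$ with $(b^{(k)}|X)/k!\in\mathcal H$.

\begin{theorem}[\cite{FF92,Fr}]\label{wakimoto}
Let $M_{\beta\gamma}\supset\OO$ be the $\beta\gamma$-system of $N_-$. There is a homomorphism of graded vertex algebras $V^{-h^\vee}(\g)\to M_{\beta\gamma}\otimes\mathcal H$ with the following properties.
\begin{enumerate}
\item The current of $X\in\g$ is the sum of the normally ordered vector field of $X$, the term $(b|\Ad\eta^{-1}X)$, and a $1$-form on $N_-$ evaluated on $\pd_t\eta$.
\item The center is mapped isomorphically onto the subalgebra of $\mathcal H$ of functions of the ${}^L\g$-oper $\pd+p_{-1}+b$. We write this map as $Z\mapsto Z[b]$.
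\item The center has generators $Z$ whose symbols are the basic invariant polynomials $I$. Such a $Z$ has conformal weight $\deg I$, and $Z[b]$ is $I(b)$ plus terms containing derivatives.
\end{enumerate}
\end{theorem}

In \cite{Fr} the opposite Borel subgroup is used, which reverses the sign of $b$. The Segal--Sugawara vector $Z_2$ has $Z_2[b]=\frac12(b|b)+(\rho|b')$.

Let $\M=U(\Lz_z)\otimes\OO$ be the $\widehat\g$-module induced from $\OO$. It contains $V^{-h^\vee}(\g)$ and has a natural map $\varpi:\M\to M_{\beta\gamma}\otimes\mathcal H$. We give $\M$ the PBW filtration, with $\M_1=\OO\oplus\Lz_z\OO$. We filter the target by the degree in the momenta and in $b$. By Theorem \ref{wakimoto} (1), $\operatorname{gr}\varpi$ is the map of symmetric algebras over $\OO$ induced by $X\mapsto\Ad\eta^{-1}X\bmod\n_+((t))$ on polar parts.

Hence, for $X\in\OO\otimes\bo((t))/\bo[[t]]$, there is a unique $Y(X)\in\M_1$ with symbol $\Ad\eta(X)$ such that $\varpi Y(X)\in\OO\otimes\mathcal H$ is the $\h$-component of $X$. We let $G[[t]]$ act on such $X$, with rational coefficients, through its action on $\Ad\eta(X)$.

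\begin{lemma}\label{Y}\hspace{1mm}
\begin{enumerate}
\item The map $Y$ is a differential operator of order at most one. It commutes with $G[[t]]$.
\item For $X\in\h$ and dual bases $X^k,X_k$ of $\g$, we have
$$Y(Xt^{-1})=\sum_k(X^kt^{-1})\cdot(X_k|\Ad\eta|_{t=0}\,X).$$
\item Fix $b\in\h[[t]]$. For central $Z$, the element $Z-Z[b]$ lies in the $\Lz_z$-submodule generated by the elements $Y(FX)-\Res(b|X)F$ with $F\in\OO$ and $X\in\bo((t))$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The currents are of degree one in the momenta, so they act on $\OO$ by first order operators. This gives the first assertion. By uniqueness, $Y$ commutes with $\g[[t]]$. This is an identity between differential operators, so it holds for rational coefficients, and it integrates to the connected group.

(2) The difference of the two sides is an element of $\OO$ of conformal weight one, that is, a $1$-form on $N_-$. It is invariant under $N_-$ and under $\h$, so it is zero.

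(3) The element $Z-Z[b]$ and the listed generators lie in the kernel of the specialization $\M\to M_{\beta\gamma}$ of $\varpi$ at $b$. The symbols of the generators generate the kernel of the associated graded map. The claim follows by induction on the filtration.
\end{proof}

\subsection{The Ward identity}
For $z\notin\R$, let $\Psi_z$ be the unique $\Lz_z$-invariant functional on $\M\otimes C_c^\infty(\X)$ with
$$\Psi_z(F\otimes f)=\langle F(\eta(0;z+t))\,f\rangle,\qquad F\in\OO .$$
It is holomorphic in $z$. If $T$ is the translation operator of $\M$, then
\begin{equation}\label{translation}
\pd_z\Psi_z(m\otimes f)=\Psi_z(Tm\otimes f).
\end{equation}
Indeed, the difference of the two sides is $\Lz_z$-invariant and vanishes on $\OO$.

Let $g_y\in G[[t]]$ be the solution of $\pd_yg_y=Ug_y$ with $g_0=1$. It carries the flag $\eta(0)$ to $\eta(y)$.

\begin{proposition}\label{ward}
There is a random linear functional $\mathcal R$ on $\M_1$ such that
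$$\Psi_z(m\otimes f)=\langle\mathcal R_{(-s)}(g_{-s}m)\,f\rangle\qquad(m\in\M_1,\ s\geq1).$$
It depends only on the $1$-jets at $\eta(0)$ of the coefficients of its argument. Its own coefficients are functionals of the path on $(-\infty,0]$ with all moments.
\end{proposition}
\begin{proof}
On $\OO$ we take $\mathcal R(F)=F(\eta(0))$. Let $m=PF$ with $P\in\Lz_z$. In $\widehat\g$ write
$$\Ad g_y(P)=P_y+X_y+k_y\in\Lz_z\oplus\g[[t]]\oplus\C .$$
Put $e_0=wf_\theta$, $\al_0=-\theta$, $\mathsf p_i=\langle e_i,P_y\rangle$, and
$$\xi(y)=\delta_{P_y}u=-\sum_{i=0}^r\mathsf p_i\al_i .$$
The element $[U,P_y]+\xi=[U,P_y]_{<0}$ lies in $\Lz_z$, and $\Res(\pd_tU|P_y)=\mathsf p_0$. Therefore
\begin{equation}\label{flow}
P_y'=[U,P_y]+\xi,\qquad X_y'=[U,X_y]-\xi,\qquad k_y'=-h^\vee\mathsf p_0 .
\end{equation}
At $w=0$, the first equation says that $\xi$ is the derivative of the $\h$-component of $P_y(0)$. By \eqref{comm}, $\xi^{(j)}=\delta_{P_y}u^{(j)}$ for $j\le n$.

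We integrate by parts along the variation $\delta u=\vartheta(y+s)\xi(y)$. Here $\vartheta$ is a fixed smooth function, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$. Read the measure $\WW$ on $[-s-1,0]$ from right to left. Then $q(0)$ has Lebesgue distribution and $u^{(n-1)}$ is a Brownian motion. The variation moves $q(0)$ by $\delta_P$, which is divergence free because it lowers weights. It moves the Brownian motion by an adapted drift. The duality between the Malliavin derivative and the It\^o integral \cite[\S1.3]{Nu} therefore gives
$$\int\delta\Phi\,d\WW=\int\Phi\Bigl(\int\mathsf B(\delta u^{(n)},\circ\,du^{(n-1)})+\frac12\int\operatorname{tr}\frac{\pd\,\delta u^{(n)}}{\pd u^{(n-1)}}\Bigr)d\WW .$$
Here the backward It\^o integral has been converted to Stratonovich form.

The variation fixes $q(-s-1)$. So we may freeze the path before $-s-1$, and with it $\eta(-s-1)$; both sides are continuous in the frozen data. We apply the formula to $\Phi=e^{-\U}F(\eta(0))f(q(0))$ and integrate over the frozen part. To justify this, first multiply $\Phi$ by a smooth cutoff function of $\U$. Apart from $e^{-\U}$, every factor and its derivative has all Wiener moments, with at most exponential growth in the initial jet. This follows from Lemma \ref{apriori} and Gronwall's inequality. Lemma \ref{expmoment} and H\"older's inequality then remove the cutoff.

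We compute the contributions of $[-s,0]$. By \eqref{noetherid}, \eqref{flow} and the Stratonovich chain rule, the Stratonovich integral and $\delta\U$ add up to
$$\bigl[\delta_{P_y}\tau+(\mu|P_y(0))\bigr]_{-s}^0 .$$
Since $\mathsf p_i'=-\al_i(u)\mathsf p_i+\langle e_i,[\Lambda,P_y]\rangle$, the part of $\xi^{(n)}$ containing $u^{(n-1)}$ is $\sum\mathsf p_i\,\al_i(u^{(n-1)})\al_i$. Thus half of the trace is
$$\tfrac12\sum_{i=0}^r(\al_i|\al_i)\mathsf p_i=h^\vee\mathsf p_0-(\rho|\xi).$$
Its integral is $k_{-s}-[(\rho|P_y(0))]_{-s}^0$. This is where the critical level enters.

By \eqref{flow}, $\delta g_y\,g_y^{-1}=-X_y$ on $[-s,0]$. Put $F_s=g_{-s}F$, so that $F(\eta(0))=F_s(\eta(-s))$. Then
$$\delta\bigl(F(\eta(0))\bigr)=-(X_{-s}F_s)(\eta(-s))+dF_s(\delta\eta(-s)).$$
Collecting the terms, we obtain
$$-\langle F\,\pi(P)f\rangle=\bigl\langle\bigl((X_{-s}+k_{-s}+\mathsf z)F_s(\eta(-s))-dF_s(\delta\eta(-s))\bigr)f\bigr\rangle,$$
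where $\mathsf z$ is the sum of the boundary terms at $-s$ and the contribution of $[-s-1,-s]$. Both $\mathsf z$ and $\delta\eta(-s)$ are linear in $P_{-s}$. Their coefficients are translates of fixed functionals with all moments, and they define $\mathcal R$ on $\Lz_z\OO$. The left side is $\Psi_z(PF\otimes f)$, and $g_{-s}(PF)=(P_{-s}+X_{-s}+k_{-s})F_s$. This completes the proof.
\end{proof}

\subsection{The Miura oper of the ground state}

\begin{theorem}\label{eigen}
There is a holomorphic function $b:\C\setminus\R\to\h$ such that
$$\int\vp_-\,Z(z)f=Z[b](z)\int\vp_-f$$
for all central $Z$ and all $f\in C_c^\infty(\X)$. It satisfies {\rm(O2)}, and in subsectors
\begin{equation}\label{leading}
zb(z)=-\beta_dz^{2n/h}\lam(z)+o(\kappa^d)\qquad(z\to\infty).
\end{equation}
\end{theorem}
\begin{proof}
Let $F\in\OO$ and $X\in\bo((t))$. We apply Proposition \ref{ward} to $m=Y(FX)$. By Lemma \ref{Y} (1), the right side depends linearly on the $2$-jet of $g_{-s}(FX)$ at $\eta(-s)$. This is the function
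$$\eta(-s)\longmapsto F(\eta(0))\,\Ad\bb(0,-s)^{-1}X,$$
where $\eta(0)$ and $\bb$ are obtained by solving \eqref{riccati} with a variable initial flag. Only finitely many powers of $t$ are involved.

Differentiate \eqref{riccati} with respect to the initial flag and to $t$. This gives a triangular system of linear equations. Its diagonal propagators are those of \eqref{contraction}, and its coefficients are bounded by polynomials in $M$. Fix $p$, and let $z$ be large in a subsector. Duhamel's formula, H\"older's inequality and \eqref{Mbound} show that the following are $O(e^{-j})$ in $L^p$, uniformly in $s\ge j$:
\begin{itemize}
\item the first two derivatives of $\eta(-s+j)$ with respect to $\eta(-s)$;
\item the $2$-jet of the restriction of $\Ad\bb(-s+j,-s)^{-1}$ to $\n_+((t))$.
\end{itemize}
Moreover
$$\pd_y\Ad\bb(y,-s)^{-1}X=-\Ad\bb(y,-s)^{-1}[e+\chi,X],$$
and $[e+\chi,X]\in\n_+((t))$. So, up to $O(e^{-j})$, the $2$-jet in question is the number $F(\eta(0))$ times the $2$-jet of $\Ad\bb(-s+j,-s)^{-1}X$. Let $s\to\infty$, use \eqref{mixing}, and then let $j\to\infty$. We obtain
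\begin{equation}\label{factor}
\Psi_z(Y(FX)\otimes f)=c_z(X)\,\Psi_z(F\otimes f).
\end{equation}
The constant $c_z(X)$ does not depend on $F$ or $f$, and it vanishes for $X\in\n_+((t))$. Define $c_z(X)$ for all nonreal $z$ by this formula, with $F=1$ and a fixed $f$. Then \eqref{factor} holds for all nonreal $z$ by analytic continuation.

Put $(b(z)|X)=c_z(Xt^{-1})$ for $X\in\h$. By the uniqueness of $Y$, we have $TY(Xt^{-k})=kY(Xt^{-k-1})$. So \eqref{translation} gives $c_z(X)=\Res(b(z+t)|X)$ for all $X$. By Lemma \ref{Y} (3), $\Psi_z((Z-Z[b])\otimes f)=0$. This is the first assertion.

For $X\in\h$ put $\Pi=\Ad\eta(0;z)X$. In Lemma \ref{Y} (2) substitute $X^kt^{-1}=P_{X^k}-X^k_-/z$. Since $\sum_k[X_k,X^k_-]=2\rho$, we get
\begin{equation}\label{bformula}
z(b(z)|X)\langle f\rangle=\bigl\langle(2\rho|\Pi)f-z\,\pi(P_\Pi)f\bigr\rangle,
\end{equation}
where $\pi$ acts only on $f$. If $X$ is the $i$-th fundamental coweight, then $\Pi$ is a real polynomial in $\eta v_i$. So (O2) follows from Lemma \ref{apriori} (1).

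By the same lemma, the component of degree $-j$ of $zP_\Pi\in L\g_{<0}$ is $O(\kappa^j)$ in every $L^p$. The operator $\pi_\infty(P)$ is zero for $\deg P<-d$ and is the scalar $\langle P,a\rangle$ for $\deg P=-d$. Hence the right side of \eqref{bformula} is
$$-\beta_dz^{2n/h}\langle(\Lambda(z)|\Pi)f\rangle+O(\kappa^{d-1}).$$
Since $(\Lambda(z)|\Pi)=(\chi-u|X)$, the estimate \eqref{leading} follows from \eqref{chi}.
\end{proof}

\begin{theorem}\label{hitchin}
Let $Z$ be a generator of the center, with symbol $I$ of degree $\Delta$. Then $z^\Delta Z(z)$ is a polynomial in $z$ with the following properties.
\begin{enumerate}
\item Its constant term is the scalar $z^\Delta Z[(\rho+\mu)/z]$.
\item For $jh>d(\Delta-1)$, its coefficient of $z^j$ is that of $I(-a(z))$.
\item The operator $\beta_d\widehat H$ is the coefficient of $z^{2n/h}$ in $z^2Z_2(z)-\frac12(a(z)|a(z))$.
\end{enumerate}
\end{theorem}
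\begin{proof}
The operator $z^\Delta Z(z)$ is obtained from a fixed $\h$-invariant element of $U(\Lz_1)$, of degree at most $\Delta$, by the substitution $P\mapsto\pi(P(w/z))$. So it is a polynomial. Its coefficient of $z^j$ is a combination of products of $l\le\Delta$ operators $\pi_\infty(P)$, with homogeneous $P$ of total degree $-jh$.

(1) The constant term is a scalar, and it is computed with the character $P\mapsto(\mu-\rho|P(0))$ alone. Let $v$ be the highest weight vector of the affine Verma module of weight $\mu-\rho$. By the residue theorem, the diagonal matrix coefficient at $v$ of vertex operators is an invariant functional for this character. So the scalar is the eigenvalue on $v$ of the mode of degree zero of $Z$. As $Z$ is $G$-invariant, this is also its eigenvalue on a lowest weight vector of weight $\rho+w_0\mu$ in the top component of a module, where $w_0\in W$ is the longest element. The vacuum vector of the Wakimoto module with $b=(\rho+w_0\mu)/z$ is such a vector. Finally, the oper of $(\rho+\mu)/z$ depends only on $W\mu$.

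(2) Give $\nabla_k$ the weight $d-k-1$. Then $\pi_\infty(P)$ has weight at most $d+\deg P$, and reordering a product changes it by terms whose weight is lower by at least $d$. The products above have weight at most $ld-jh$. If $jh>d(\Delta-1)$, only $l=\Delta$ contributes and the ordering is irrelevant. So the coefficient can be computed by replacing $\nabla_k$ with $p_k$. By \eqref{symbols}, this turns $-z\pi_\infty(P_X)$ into $-(X|R_{>0}(z))$. The coefficient is therefore that of $I(-R_{>0})$. In this range it agrees with that of $I(-R)=I(-a)$.

(3) Here $jh=d-1$. Since $\ab_{d-1}=0$, the operator $\pi_\infty(P)$ has no component of weight $d+\deg P-1$, and $\widehat H$ has none of weight $d$. So the terms with $l=1$, and all ordering corrections, have weight exactly $1$. They are linear functions of $u$, and modulo such functions we may again replace $\nabla_k$ with $p_k$. We have $R_d+R_{d-1}=\beta_dw^{2n/h}U$ and $(R|R)=(a|a)$. Hence the coefficient of $z^{2n/h}$ in $\frac12(R_{>0}|R_{>0})-\frac12(a|a)$ is $-\beta_d\langle U,R\rangle$. By \eqref{symbols}, the symbol of $\widehat H$ is $-\langle U,R\rangle-(\mu|u)$. Thus (3) holds up to a linear function of $u$. By \eqref{ground} and Theorem \ref{eigen}, the positive function $\vp_-$ is an eigenfunction of multiplication by this linear function. So the linear function is zero.
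\end{proof}

\section{Exact solution}

\subsection{The Bethe ansatz equations}
By Theorems \ref{eigen} and \ref{hitchin}, the functions $Z[b]$ are Laurent polynomials. This is (O1). The next lemma applies both to this $b$ and to any solution of (O).

\begin{lemma}\label{stokes}
Suppose that $b$ satisfies {\rm(O1)}, {\rm(O2)} and \eqref{leading}. Then $b$ extends holomorphically from the upper half-plane across $\R\setminus\{0\}$. We have $b_i=Q_i'/Q_i$, where $Q_i$ is positive on $-\Gamma_i$ and \eqref{TBA} holds. In the closed upper half-plane, $zb$ has an asymptotic expansion in powers of $z^{-1/h}$, with constant term $(1-d/h)\rho$.
\end{lemma}
\begin{proof}
In this proof $N_+$ and $B_-$ are subgroups of the dual group. Let $\mathsf n(z)\in N_+$ transform $\pd_z+p_{-1}+b$ into the Drinfeld--Sokolov canonical form $\nabla$ of the oper. It is a differential polynomial in $b$, and the flag $\mathsf nB_-$ is horizontal and determines $b$.

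Apply the gauge transformation $z^{(1-d/h)\rho}$. By (O1) and \eqref{leading}, $\nabla$ becomes
$$\pd_z+z^{d/h-1}\bigl(C+O(z^{-1/h})\bigr).$$
Here $C$ is conjugate to the regular element $c=-\beta_dz^{-1/h}\lam(z)$, where $\im z>0$. In subsectors, the flag converges to the flag fixed by $C$ which corresponds to $c$. We use the standard existence theorem at an irregular singularity with regular semisimple leading term \cite{Wa,Bo}. In a narrow sector around a half-line $\Gamma$ there is a fundamental solution $\mathsf U(z)e^{-\Theta(z)}$. Here $\mathsf U$ has an asymptotic power series in $z^{-1/h}$, the function $\Theta\sim\frac hdcz^{d/h}$ is $\h$-valued, and $\mathsf U(\infty)B_-$ is our limit flag.

Since $d\equiv1\bmod2h$, the real part of $-\Theta$ tends to infinity inside the dominant chamber along rays slightly above $\Gamma$. Along such a ray $e^{-\Theta}$ expands the cell $N_+B_-/B_-$. So $\mathsf UB_-$ is the only horizontal flag with the given limit, and it is the flag of $b$. Thus $zb$ has an asymptotic expansion near each half-line. Both expansions are the unique formal Miura form with leading term \eqref{leading}. By the Phragm\'en--Lindel\"of principle, the expansion holds in the closed half-plane.

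In the same way, the flag of $b$ from the lower half-plane is $\mathsf U\sigma_\Gamma B_-$. Hence, for large $y\in\Gamma$, the two Miura forms $b$ and $\bar b$ differ by a gauge transformation in $N_+\cap B_-\sigma_\Gamma B_-$. It is a product of commuting elements $\exp(y_i\check e_i)$ with $\Gamma_i=\Gamma$, where $\check e_i$ are the Chevalley generators of ${}^L\g$. The gauge equation reads
$$y_i=\bar b_i-b_i,\qquad y_i'+y_i^2+(b|\al_i^\vee)y_i=0 .$$
By \eqref{leading}, $\im b_i>0$ for large $y\in\Gamma_i$. We obtain
\begin{equation}\label{logder}
(\log\im b_i)'=-\re(b|\al_i^\vee).
\end{equation}
The constant term of $zb$ is real by (O2). Since $\im b_i$ is asymptotic to a multiple of $|y|^{d/h-1}$, equation \eqref{logder} shows that this term is $(1-d/h)\rho$.

Put $Q_i=\exp\int b_i$ on $D_i$, normalized to be positive on $-\Gamma_i$. It is the lowest component of a horizontal section of $\nabla$, in the representation whose lowest weight is minus the $i$-th fundamental weight of ${}^L\g$. So it continues holomorphically across $\Gamma_i$. By \eqref{logder},
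$$\im(\bar Q_iQ_i')=C_i\prod_{j\ne i}Q_j^{-\al_j(\al_i^\vee)},\qquad C_i>0,$$
for large $y\in\Gamma_i$, and hence on all of $\Gamma_i$ by analyticity. In particular $Q_i$ has no zeros there. As the Cartan matrix is invertible, we can rescale the $Q_j$ so that all $C_i=1$.
\end{proof}

\subsection{The free energy}

\begin{theorem}\label{main}
The function $b$ of Theorem \ref{eigen} is the only function satisfying {\rm(O)}. It satisfies \eqref{TBA}, and the free energy is given by the first formula in \eqref{solution}.
\end{theorem}
\begin{proof}
We first check (O3). By Theorem \ref{hitchin} (2) and Theorem \ref{wakimoto} (3),
$$I(zb)=I(-a^\natural)+O(\kappa^{d(\Delta-1)})$$
for every basic invariant $I$. The quotient map $\h\to\h/W$ is locally invertible at the regular element $\lam$. So \eqref{leading} gives $zb=-a^\natural+O(1)$.

By Theorem \ref{hitchin} (1), the oper has a regular singularity at $0$, with the same exponents as the oper of $(\rho+\mu)/z$. These exponents are real. So $Q_i$ is a finite sum of terms $z^\nu(\log z)^k$, $\nu\in\R$, with holomorphic coefficients. Therefore
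\begin{equation}\label{atzero}
zb=b_0+O(1/|\log|z||)
\end{equation}
in the closed half-plane, with $b_0-\rho\in W\mu$. By \eqref{TBA}, the bounded function $|y|\im b_i$ is comparable to $|y|^{1-(b_0|\al_i^\vee)}$ times a power of $|\log|y||$. Hence $b_0-\rho$ is antidominant, and (O3) holds.

Let $\tilde b$ be another solution of (O). Lemma \ref{stokes} applies to it. By (O1) and (O3) its oper has the same regular singularity at $0$, so \eqref{atzero} holds for $\tilde b$. Consider the harmonic function $\phi=\sum\al_i\log|Q_i/\tilde Q_i|$ on a half-annulus in the upper half-plane. On the large arc we have $\phi=O(1)$ and $|z||\nabla\phi|=O(\kappa^{-1})$. On the small arc we have $\phi=O(\log|\log|z||)$ and $|z||\nabla\phi|=O(1/|\log|z||)$. So the contributions of the arcs to Green's formula tend to zero. Put $\varrho_i=\im b_i$ and $\tilde\varrho_i=\im\tilde b_i$. By \eqref{TBA},
$$\int|\nabla\phi|^2=-\sum_i\frac{(\al_i|\al_i)}2\int_{\Gamma_i}(\varrho_i-\tilde\varrho_i)(\log\varrho_i-\log\tilde\varrho_i)\,dy\le0 .$$
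Hence $\tilde b=b$.

Write $zb=-a^\natural+(1-d/h)\rho+b_{-1}z^{-1/h}+\cdots$. By Theorem \ref{hitchin} (3), Theorem \ref{eigen} and \eqref{ground}, the number $-\beta_d\F$ is the coefficient of $z^{(d-1)/h}$ in
$$\tfrac12(zb|zb)+z^2(\rho|b')-\tfrac12(a^\natural|a^\natural).$$
As $\ab_{d-1}=0$, this coefficient is $-\beta_d(\lam|b_{-1}z^{-1/h})$. This proves the formula for $\F$.
\end{proof}

\subsection{The Floquet exponent}

\begin{theorem}\label{floquet}
For $z\notin\R$, the function $b(z)$ is differentiable in $\beta_1$, and $\pd b/\pd\beta_1=-h\,\pd\gamma/\pd z$.
\end{theorem}
\begin{proof}
Let $X\in\h$, and first let $z$ be large in a subsector. By \eqref{contraction}, the limit
$$\Pi(x)=\lim_{y\to\infty}\Ad\bigl(\eta(x)\bb(y,x)^{-1}\bigr)X$$
exists in any given $L^p(\PP)$. It is stationary, lies in $\Ad\eta(X+\n_+)$, and satisfies $\Pi'=[U,\Pi]$.

Replace $\beta_1$ by $\beta_1+\ve$ on $[-\ell,0]$ only. That is, multiply $\PP_-$ by $\exp(-\ve\int_{-\ell}^0H_1)$, and denote the resulting integral by $\langle\ \rangle_\ell$. Since $\delta_P\tau_\Lambda=\langle\Lambda,P\rangle$, the proof of Proposition \ref{ward} acquires the extra term $\ve[\langle\Lambda,P_y\rangle]_{-\ell}^0$. Its value at $0$ changes $\pi$ into the representation for $\beta_1+\ve$. Let $\Psi^\ell_z$ be the functional defined by this representation and by $\langle\ \rangle_\ell$. Take $m=Y(Xt^{-1})$ and let $s\to\infty$, as in the proof of Theorem \ref{eigen}. Since $\langle\Lambda,P_{X'}\rangle=(\Lambda(z)|X')/z$ for $X'\in\g$, we obtain
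$$\Psi_z^\ell(m\otimes f)=(b|X)\langle f\rangle_\ell-\frac\ve z\Bigl\langle\bigl(\Lambda(z)\bigm|\Ad(\eta(-\ell)\bb(0,-\ell)^{-1})X\bigr)f\Bigr\rangle_\ell .$$
Divide by $\langle f\rangle_\ell$ and let $\ell\to\infty$. The bound \eqref{Mbound} holds uniformly for the normalized measures. By Theorem \ref{gibbs}, they converge near $0$ to the measure for $\beta_1+\ve$. Near $-\ell$ they converge to the probability measure $\PP_\ve$ with parameter $\beta_1$ on the left half-line and $\beta_1+\ve$ on the right half-line. Hence
$$(b_{\beta_1+\ve}-b_{\beta_1}|X)=-\frac\ve z\,\E_\ve(\Lambda(z)|\Pi(0)).$$
By Lemma \ref{expmoment}, $\T_1$ is norm continuous in $\beta_1$. So $\PP_\ve\to\PP$ in total variation on bounded intervals. By \eqref{contraction}, $\Pi(0)$ is approximated by local functionals uniformly in $\ve$. Therefore
$$(\pd b/\pd\beta_1|X)=-\E(\Lambda(z)|\Pi)/z .$$

By \eqref{riccati} and $[\rho^\vee,\Lambda(z)]=\Lambda(z)-hzf_\theta$, we have
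$$(\rho^\vee|\Pi)'=(\Lambda(z)|\Pi)-hz(f_\theta|\Pi),\qquad(\pd_z\eta\,\eta^{-1}|\Pi)'=(f_\theta|\Pi)-(\pd_z\chi|X).$$
The left sides have mean zero by stationarity. So $\E(\Lambda(z)|\Pi)=hz(\pd_z\gamma|X)$, which proves the formula for large $z$.

Finally, $\gamma$ is continuous in $\beta_1$ for large $z$, and hence for all nonreal $z$ by Vitali's theorem. The formula, integrated in $\beta_1$, extends to all nonreal $z$ by analyticity. This completes the proof.
\end{proof}

\end{document}
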